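# Critical exponents without damping: higher-order waves, the Schrödinger equation, and stratified groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical exponent for small-data global existence for $u_{tt}+(-\Delta)^\sigma u=|u|^p$ on $\mathbb R^n$, for every $n$ and every $\sigma>1$. In high dimensions it is a Strauss-type exponent, strictly larger than the one given by scaling. The same method shows that the critical exponent for $iu_t+\Delta u=|u|^p$ is the Strauss exponent. It also shows that arbitrarily small, smooth, compactly supported data blow up for $iu_t+\Delta u=|u|^2$ in $\mathbb R^3$. Finally, we extend the blow-up half of the Strauss conjecture, including its endpoint, to every stratified Lie group.

## 1. Introduction

Ruzhansky and Tokmagambetov [RT] proved small-data global existence for $u_{tt}+\mathcal Ru+bu_t+mu=f(u)$, where $\mathcal R$ is a positive Rockland operator on a graded group. Their basic examples are sub-Laplacians and powers of the Euclidean Laplacian. Their assumption $b,m>0$ gives exponential decay, so powers arbitrarily close to $1$ are allowed. For $m=0<b$, Georgiev and Palmieri [GP] found the critical exponent on the Heisenberg group. We remove both terms and study

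$$u_{tt}+\mathcal Ru=|u|^p,\qquad (u,u_t)|_{t=0}=\varepsilon(f,g), \tag{W}$$

together with its first-order counterpart on $\mathbb R^n$,

$$iu_t+\Delta u=|u|^p,\qquad u|_{t=0}=\varepsilon f. \tag{S}$$

A nonzero complex coefficient in front of $|u|^p$ in (S) can be removed by multiplying $u$ by a constant.

### 1.1 Previous results

Suppose that $\mathcal R$ has degree $2\sigma$ and the group has homogeneous dimension $Q$. The test function method [MP] gives blow-up for (W) up to the Kato exponent
$$p_K=\frac{Q+\sigma}{(Q-\sigma)_+}.$$
Let $p_S(N)$ denote the Strauss exponent, the positive root of $(N-1)p^2-(N+1)p-2=0$.

* **The wave equation on $\mathbb R^n$.** The critical exponent is $p_S(n)$, by work of John, Glassey, Sideris, Schaeffer, Georgiev–Lindblad–Sogge, Yordanov–Zhang, Zhou and others. See [WY].

* **Higher order.** For $\mathcal R=(-\Delta)^\sigma$ with $\sigma>1$, Ebert and Lourenço [EL] showed that $p_K$ is critical when $\sigma<n\le2\sigma$; see [AE] for a recent account. With a non-effective damping term, D'Abbicco and Ebert [DE] showed that $p_K$ is critical when $n>\sigma$ and $n^2-(3\sigma-2)n-2\sigma\le0$. They asked whether the exponent changes in higher dimensions. To my knowledge, no blow-up result for small localized data was known above $p_K$.

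* **The Schrödinger equation.** Small localized data give global solutions for energy-subcritical $p>p_S(n+1)$ [St]. Ikeda and Wakasugi [IW] proved blow-up for $p\le1+2/n$ under a sign condition. For larger $p$, small-data blow-up was known for slowly decaying data [II]. Scattering in weighted spaces is known to fail below the Strauss exponent [MS]; see also [GMT]. In $\mathbb R^3$, where $p_S(4)=2$, small solutions are global for the nonlinearities $u^2$ and $\bar u^2$ (see [GMS]) and almost global for $|u|^2$ [GH]. Global existence for $|u|^2$ was left open; see [Wa, Su].

* **The Heisenberg group.** For the sub-Laplacian, the best blow-up range I know is $p\le p_K=(Q+1)/(Q-1)$, due to Pohozaev and Véron [PV].

### 1.2 Results

On $\mathbb R^n$ we have $Q=n$. Let $\mathcal R=\omega(D)^2$, where $\omega\in C^\infty(\mathbb R^n\setminus0)$ is positive, even, homogeneous of degree $\sigma>1$, and satisfies $\det\nabla^2\omega\ne0$. The main example is $\mathcal R=(-\Delta)^\sigma$.

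Put $p_E=(n+2\sigma)/(n-2\sigma)_+$ for (W), and $p_E=(n+2)/(n-2)_+$ for (S). For Schwartz data and $1<p<p_E$, each equation has a unique maximal mild solution $u\in C([0,T_\varepsilon);L^{p+1})$. If $T_\varepsilon<\infty$, then $\|u(t)\|_{p+1}$ is unbounded (see Section 2). By Sobolev embedding, this class contains the finite-energy solutions.

Let $p_*$ be the positive root of
$$np^2-(n+2\sigma+2)\,p-2(\sigma-1)=0.$$

**Theorem 1.** *The critical exponent of* (W) *on $\mathbb R^n$ is $p_c=\max\{p_K,p_*\}$. More precisely, let $f,g$ be real Schwartz functions.*

(a) *If $p_c<p<p_E$, then $T_\varepsilon=\infty$ for all small $\varepsilon$.*

(b) *If $p_K<p<p_*$ and $(f,g)\neq(0,0)$, then for all small $\varepsilon>0$,*
$$T_\varepsilon\le C\varepsilon^{-\Lambda},\qquad \Lambda=\frac{2\sigma p(p-1)}{2\sigma(p+1)-(np-2)(p-1)}.$$
*If $\sigma\ge2$, this exponent is sharp: $T_\varepsilon=\varepsilon^{-\Lambda+o(1)}$.*

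(c) *If $1<p\le p_K$ and $\int g>0$, then $T_\varepsilon<\infty$ for all $\varepsilon>0$.*

(d) *If $\mathcal R=\Delta^2$, $5\le n\le9$, $p=p_*$ and $(f,g)\ne(0,0)$, then $T_\varepsilon<\infty$ for all small $\varepsilon>0$.*

The range in (a) is nonempty whenever $n>\sigma$. One has $p_*>p_K$ exactly when $n^2-(3\sigma-2)n-2\sigma>0$. So, without damping, the exponent changes at precisely the dimension where the result of [DE] stops. For the plate equation this happens for $n\ge5$. For example, in dimension $7$ we have $p_c=2$, whereas $p_K=9/5$.

**Theorem 2.** *The critical exponent of* (S) *is $p_S(n+1)$ in every dimension. More precisely, let $f\ne0$ be a Schwartz function.*

(a) *If $1+2/n<p<p_S(n+1)$, then for all small $\varepsilon>0$,*
$$T_\varepsilon\le C\varepsilon^{-4p(p-1)/(2+(n+2)p-np^2)}.$$

(b) *If $n\le5$ and $p=p_S(n+1)$, then $T_\varepsilon<\infty$ for all small $\varepsilon>0$. In particular, this holds for $iu_t+\Delta u=|u|^2$ in $\mathbb R^3$.*

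Now let $\mathbb G$ be a stratified group of topological dimension $n\ge2$ and homogeneous dimension $Q$. Let $\mathcal L=-\sum X_j^2$ be a sub-Laplacian and $d$ its Carnot–Carathéodory distance. Write $|x|=d(e,x)$, where $e$ is the identity.

**Theorem 3.** *Let $1<p\le p_S(2Q-n)$ and $\varepsilon>0$. Let $f,g\ge0$ be integrable, supported in $\{|x|\le1\}$, and not both zero. Then* (W) *with $\mathcal R=\mathcal L$ has no weak solution $u\in L^p_{\rm loc}([0,\infty)\times\mathbb G)$ supported in $\{|x|\le t+1\}$.*

The support condition expresses finite propagation speed. On $\mathbb R^n$, Theorem 3 is the blow-up half of the Strauss conjecture. On every stratified group $p_S(2Q-n)>p_K$, since this inequality is equivalent to $(n+1)(Q+1)>4Q$. On Heisenberg groups the exponent is $p_S(Q+1)$.

The new results are Theorem 1(b),(d), the blow-up statements of Theorem 2, and Theorem 3 for non-abelian groups. Parts (a) and (c) of Theorem 1 use standard methods and are proved for completeness. I do not settle the endpoints $p=p_*$ and $p=p_S(n+1)$ outside the listed cases. I also do not claim that Theorem 3 is sharp on non-abelian groups.

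### 1.3 The method

The test function method bounds the integral of $|u|^p$ over $\{|x|\le\rho,\ t\le\rho^\sigma\}$ by $\rho^\kappa$, for an explicit $\kappa$. A free wave of unit frequency leaves this region by time of order $\rho\ll\rho^\sigma$, and on its way it contributes $\varepsilon^p\rho^{n+1-np/2}$. Below the critical exponent, a global solution therefore cannot contain a free wave. This is related to the non-scattering results of [MS].

The main new step is to show that a global solution with small data must contain such a wave. Perturbation theory controls the interaction with a test wave up to a time $\varepsilon^{-\alpha}$. The a priori bound controls the interaction at all later times.

## 2. Linear estimates and existence

In Sections 2–4 we work on $\mathbb R^n$. Constants may depend on $n,p,\omega,f,g$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\gamma(q)=n(\frac12-\frac1q)$. For (S) we set $\omega=|\xi|^2$ and $\sigma=2$.

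Let $k$ be the order of the equation in time, and define
$$\kappa=n+\sigma-k\sigma p',\qquad \beta=n+1-\frac{np}2 .$$
The following table also defines an exponent $\theta_0$.

| | $k$ | $\kappa$ | $\theta_0$ | $\kappa>0$ means | $\kappa<\beta$ means |
|---|---|---|---|---|---|
| (W) | 2 | $n-\sigma\frac{p+1}{p-1}$ | $\frac n\sigma\frac{p-1}{p+1}-1$ | $p>p_K$ | $p<p_*$ |
| (S) | 1 | $n-\frac2{p-1}$ | $\frac n2\frac{p-1}{p+1}$ | $p>1+\frac2n$ | $p<p_S(n+1)$ |

For (W), put $K(t)=\sin(t\omega(D))/\omega(D)$ and $u_0(t)=\cos(t\omega(D))f+K(t)g$. For (S), put $K(t)=-ie^{it\Delta}$ and $u_0(t)=e^{it\Delta}f$. A mild solution is a solution of
$$u(t)=\varepsilon u_0(t)+\int_0^tK(t-s)|u(s)|^p\,ds. \tag{2.1}$$

The next estimate is known; compare [Mi, EL].

**Lemma 4.** *Consider* (W). *Let $2\le q<\infty$, $1\le a\le q'$ and $\theta=\frac n\sigma(\frac1a-\frac1q)-1$. If $-1<\theta<\gamma(q)$, then*
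$$\|K(t)h\|_q\lesssim t^{-\theta}\|h\|_a .$$
*If also $\theta>0$, then $\|u_0(t)\|_q\lesssim\langle t\rangle^{-\theta}$.*

*Proof.* By scaling, take $t=1$, and decompose into dyadic frequencies $|\xi|\sim\mu$. For $\mu\le1$, Young's inequality bounds the $L^a\to L^q$ norm of the piece by $C\mu^{\sigma(1+\theta)}$.

For $\mu\ge1$, stationary phase and interpolation with $L^2$ bound the $L^{q'}\to L^q$ norm of the corresponding piece of $e^{\pm i\omega(D)}$ by $C\mu^{n(1/q'-1/q)-\sigma\gamma(q)}$. By Bernstein's inequality, the piece of $K(1)$ has $L^a\to L^q$ norm at most $C\mu^{\sigma(\theta-\gamma(q))}$. Both dyadic sums converge.

If $\theta>0$, the same proof applies to $\cos(t\omega(D))/\omega(D)$, whose low-frequency pieces have norm $O(\mu^{\sigma\theta})$. Apply this to $\omega(D)f\in L^a$. For $t\le1$, use the Hausdorff–Young inequality. ∎

In both equations, $p<p_E$ is equivalent to $\theta_0<1$. For (W) this implies $\theta_0<(1+\theta_0)/2=\gamma(p+1)/\sigma$. Lemma 4, or the usual dispersive estimate for (S), gives
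$$\|K(t)h\|_{p+1}\lesssim t^{-\theta_0}\|h\|_{(p+1)/p},\qquad \theta_0\le\gamma(p+1). \tag{2.2}$$
If $\kappa>0$, then $\theta_0>0$ and $\|u_0(t)\|_{p+1}\lesssim\langle t\rangle^{-\theta_0}$.

Thus (2.1) is a Volterra equation in $L^{p+1}$ with a locally integrable kernel and a nonlinearity that is Lipschitz on bounded sets. Local existence, uniqueness and the continuation criterion follow by contraction.

In the rest of this section we consider (W) with $\kappa>0$. Put
$$\theta(r)=\frac{n(p-1)}{\sigma r}-1,\qquad r_0=\frac{np(p-1)}{\sigma(p+1)}.$$
Then
$$r_0>p,\qquad \theta(r_0)=\frac1p,\qquad \gamma(r_0)-\frac1p=\frac{\kappa-\beta}p.$$

Suppose that $\max\{2,p\}\le r\le p+1$ and $\theta:=\theta(r)<\gamma(r)$. For $q\in\{r,p+1\}$, define $a$ by $\frac1a=\frac{p-1}r+\frac1q$. Then $1\le a\le q'$, so Lemma 4 and Hölder's inequality give
$$\|K(t)(|u|^p-|v|^p)\|_q\lesssim t^{-\theta}(\|u\|_r+\|v\|_r)^{p-1}\|u-v\|_q. \tag{2.3}$$
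We use the norm
$$\|u\|_{X_T}=\sup_{0\le t<T}\langle t\rangle^\theta\big(\|u(t)\|_r+\|u(t)\|_{p+1}\big).$$

**Proof of Theorem 1(a).** We follow Strauss [St]. We can choose $r$ as above with
$$1/p<\theta(r)<\min\{1,\gamma(r)\}.$$
Indeed, if $\theta_0>1/p$, take $r=p+1$. Otherwise $r_0\le p+1$, and we take $r$ slightly below $r_0$. This works because $\kappa>\beta$ gives $\gamma(r_0)>1/p$, and in particular $r_0>2$.

Now $\|u_0\|_{X_\infty}<\infty$, and
$$\int_0^t(t-s)^{-\theta}\langle s\rangle^{-p\theta}ds\lesssim\langle t\rangle^{-\theta}.$$
By (2.3), the right side of (2.1) is a contraction on a ball of radius $C\varepsilon$ in $X_\infty$. ∎

**Proof of the lower bound in Theorem 1(b).** Let $\sigma\ge2$ and $0<\kappa<\beta$. Then $\gamma(r_0)<1/p<1<\gamma(p+1)$. Choose $r_1\in(r_0,p+1)$ with $\gamma(r_1)=1/p$, and take $r$ slightly above $r_1$. Then $0<\theta<1/p<\gamma(r)$.

For $q\in\{r,p+1\}$, let $a$ decrease from its value in (2.3) to $1$. The exponent in Lemma 4 then increases from $\theta$ to
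$$\frac n{\sigma q'}-1>\frac n{\sigma p'}-1>\frac1p.$$
Stopping just above $1/p$, we get $\|u_0(t)\|_q\lesssim\langle t\rangle^{-\theta_1}$ for some $\theta_1>1/p$.

Write $u=\varepsilon u_0+v$. For $T\ge1$, put $z=\varepsilon^{p(p-1)}T^{1-p\theta}$. By (2.3), on the ball $\|v\|_{X_T}\le C_1\varepsilon^p$ the Duhamel term has norm at most $C\varepsilon^p(1+C_1^pz)$. Its Lipschitz constant is at most $C(z^{1/p}+C_1^{p-1}z)$. It is therefore a contraction if $C_1=2C$ and $z$ is small.

Hence $T_\varepsilon\gtrsim\varepsilon^{-p(p-1)/(1-p\theta)}$. As $r\downarrow r_1$, we have $1-p\theta\to(p-1)(\beta-\kappa)/\sigma$. So the exponent tends to $\sigma p/(\beta-\kappa)=\Lambda$. ∎

## 3. Blow-up below the critical exponent

We treat both equations together, and write $F=|u|^p$. Define
$$P=\partial_t^2+\mathcal R,\qquad B(\varphi)=\int\big(g\,\varphi(0)-f\,\varphi_t(0)\big)dx\qquad\text{for (W)},$$
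$$P=-i\partial_t+\Delta,\qquad B(\varphi)=i\int f\,\varphi(0)\,dx\qquad\text{for (S)}.$$
Let $\varphi$ be smooth, with compact time support in $[0,T_\varepsilon)$ and all derivatives in $C_t(L^1\cap L^\infty)$. Then
$$\iint F\varphi+\varepsilon B(\varphi)=\iint u\,P\varphi. \tag{3.1}$$
If $\varphi$ has spatial frequencies in a fixed annulus, this follows from (2.1) and Fubini's theorem. The general case follows by Littlewood–Paley truncation, which converges in $L^q$ for $1<q<\infty$.

Fix a smooth function $0\le\eta\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$w(x)=\langle x\rangle^{-n-1},\qquad M(\rho)=\int_0^{\rho^\sigma}\!\!\int F(t,x)\,w(x/\rho)\,dx\,dt .$$

### 3.1 The a priori bound

The next lemma is the test function method, with a polynomial weight as in [Fu].

**Lemma 5.** *If $\kappa\ge0$, $\varepsilon\le1$, $\rho\ge1$ and $2\rho^\sigma<T_\varepsilon$, then $M(\rho)\le C\rho^\kappa$.*

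*Proof.* We first check that $|\mathcal Rw|\lesssim w$. For a large integer $J$, a dyadic decomposition shows that the kernel of $\omega(\xi)^2\langle\xi\rangle^{-2J}$ is $O(\langle x\rangle^{-n-2\sigma})$, hence $O(w)$. Also $|(1-\Delta)^Jw|\lesssim w$ and $w*w\lesssim w$. This proves the claim. Clearly $|\Delta w|\lesssim w$ as well.

Take $\varphi=\eta(t/\rho^\sigma)^\ell\, w(x/\rho)$, with an integer $\ell>2p'$. Then
$$|P\varphi|\lesssim\rho^{-k\sigma}\eta(t/\rho^\sigma)^{\ell-2}w(x/\rho).$$
By Young's inequality,
$$\iint|u\,P\varphi|\le\frac12\iint F\varphi+C\rho^{n+\sigma-k\sigma p'}.$$
So (3.1) gives
$$\tfrac12M(\rho)+\varepsilon\operatorname{Re}B(\varphi)\le C\rho^\kappa. \tag{3.2}$$
Finally, $|B(\varphi)|\le\|f\|_1+\|g\|_1$. ∎

**Proof of Theorem 1(c).** Suppose that $T_\varepsilon=\infty$. Inequality (3.2) holds for all $\kappa$ and $\varepsilon$, and $B(\varphi)\to\int g>0$ as $\rho\to\infty$. This is a contradiction if $\kappa<0$.

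If $\kappa=0$, then (3.2) gives $u\in L^p((0,\infty)\times\mathbb R^n)$. The functions $P\varphi$ are bounded in $L^{p'}$ and tend to zero uniformly, hence weakly. So the right side of (3.1) tends to zero, while the left side does not. ∎

For the rest of Sections 3 and 4, assume that $0<\kappa\le\beta$ and $\varepsilon\le1$. In both equations, $\kappa>0$ implies $p>1+2/n$. Therefore
$$0<\kappa\le\beta<n/2. \tag{3.3}$$

### 3.2 Testing against free waves

For $\chi\in C_c^\infty(\mathbb R^n\setminus0)$, let
$$\psi(t,x)=\int e^{i(x\cdot\xi+t\omega(\xi))}\chi(\xi)\,d\xi,\qquad \psi_\rho(t,x)=\psi(t/\rho^\sigma,x/\rho).$$
Then $P\psi_\rho=0$. Stationary phase for $|x|\le C\langle t\rangle$, and integration by parts elsewhere, give
$$|\psi|+|\psi_t|\lesssim\langle t\rangle^{-n/2}\,w(x/\langle t\rangle). \tag{3.4}$$
We measure the component of $u$ along $\psi_\rho$, at times of order $\rho^\sigma\tau$, by
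$$A(\rho,\tau)=\varepsilon B(\psi_\rho)+\iint F\,\psi_\rho\;\eta\Big(\frac t{\rho^\sigma\tau}\Big).$$

**Lemma 6.** *Let $\rho\ge1$, $\tau^{\sigma-1}\ge2$ and $2(\rho\tau)^\sigma<T_\varepsilon$. Then*
$$\int_{\rho^\sigma\tau}^{2\rho^\sigma\tau}\!\!\int F|\psi_\rho|\lesssim\rho^\kappa\tau^{\kappa-n/2}, \tag{3.5}$$
$$|A(\rho,\tau)|^p\lesssim\rho^{(p-1)\kappa}\,\tau^{-\beta}\int_{\rho^\sigma\tau}^{2\rho^\sigma\tau}\!\!\int F\,w\Big(\frac x{\rho\tau}\Big). \tag{3.6}$$
*The last integral is at most $M(\rho\tau)$.*

*Proof.* The last assertion holds because $2\rho^\sigma\tau\le(\rho\tau)^\sigma$. Together with (3.4) and Lemma 5, it gives (3.5).

For (3.6), use (3.1) with $\varphi=\eta(t/(\rho^\sigma\tau))\psi_\rho$. This gives $A(\rho,\tau)=\iint u\,P\varphi$. In $P\varphi$, at least one time derivative falls on the cutoff. So $P\varphi$ is supported in $\rho^\sigma\tau\le t\le2\rho^\sigma\tau$, and
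$$|P\varphi|\lesssim\rho^{-k\sigma}\tau^{-1-n/2}\,w\big(x/(\rho\tau)\big).$$
On this time interval, the measure $w(x/(\rho\tau))\,dx\,dt$ has mass $C\rho^{n+\sigma}\tau^{n+1}$. Hölder's inequality gives (3.6), because
$$\big(\rho^{-k\sigma}\tau^{-1-n/2}\big)^p\big(\rho^{n+\sigma}\tau^{n+1}\big)^{p-1}=\rho^{(p-1)\kappa}\tau^{-\beta}.\qquad∎$$

### 3.3 The initial wave persists

**Proposition 7.** *Suppose that the data are nonzero. There are $c>0$ and $0<\alpha<p/(\frac n2-\kappa)$ such that, for all small $\varepsilon$,*
$$M(\tau)\ge c\,\varepsilon^p\tau^\beta\qquad\text{whenever }\ \tau\ge\varepsilon^{-\alpha}\ \text{ and }\ 2(2\tau)^\sigma<T_\varepsilon .$$

*Proof.* Choose $\chi$ so that $B(\psi)=1$. For (S) this is possible because $f\ne0$. For (W) it is possible because $g-i\omega(D)f\neq0$, as $g$ and $\omega(D)f$ are real and not both zero.

*Step 1: exponents.* Put $b=0$ for (W) and $b=\theta_0/2$ for (S). Let $\delta=1-\theta_0-(p-1)b$. A direct calculation gives
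$$(p-1)\Big(\frac n2-\kappa\Big)=\begin{cases}\frac12\sigma(p+1)\,\delta&\text{for (W)},\\[2pt] 2\delta&\text{for (S)}.\end{cases}$$
By (3.3), it follows that $0<\delta<(p-1)(\frac n2-\kappa)$. In particular, $\theta_0<1$ and $pb<1$. We can therefore choose $\alpha$ with
$$1<\alpha\Big(\frac n2-\kappa\Big)<p,\qquad \alpha\delta<p-1.$$
Set $t_\varepsilon=\varepsilon^{-\alpha}$. As $\varepsilon\to0$,
$$\varepsilon^{p-1}t_\varepsilon^\delta\to0,\qquad t_\varepsilon^{\kappa-n/2}=o(\varepsilon). \tag{3.7}$$
Let $\tau$ be as in the statement, so that $t_\varepsilon\le\tau<T_\varepsilon$.

*Step 2: early times.* Let $X(T)=\sup_{t\le T}\langle t\rangle^b\|u(t)\|_{p+1}$. We have
$$\int_0^t(t-s)^{-\theta_0}\langle s\rangle^{-pb}ds\lesssim\langle t\rangle^{\delta-b}.$$
So (2.1) and (2.2) give
$$X(T)\le C\varepsilon+Ct_\varepsilon^\delta X(T)^p\qquad(T\le t_\varepsilon).$$
By (3.7) and the continuity of $X$, we get $X(t_\varepsilon)\lesssim\varepsilon$. Also, (3.4) gives $\|\psi(t)\|_{p+1}\lesssim\langle t\rangle^{-\gamma(p+1)}\le\langle t\rangle^{-\theta_0}$. Hence
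$$\int_0^{t_\varepsilon}\!\!\int F|\psi|\lesssim\varepsilon^p\int_0^{t_\varepsilon}\langle t\rangle^{-pb-\theta_0}dt\lesssim\varepsilon^pt_\varepsilon^\delta=o(\varepsilon).$$

*Step 3: late times.* Apply (3.5) with $\rho=1$ on the intervals $[2^jt_\varepsilon,2^{j+1}t_\varepsilon]$, for all $j\ge0$ with $2^jt_\varepsilon\le2\tau$. Since $\kappa<n/2$, summing gives
$$\int_{t_\varepsilon}^{2\tau}\!\!\int F|\psi|\lesssim t_\varepsilon^{\kappa-n/2}=o(\varepsilon),$$
uniformly in $\tau$.

Steps 2 and 3 show that $|A(1,\tau)-\varepsilon|\le\varepsilon/2$ for small $\varepsilon$. Now (3.6) gives $(\varepsilon/2)^p\lesssim\tau^{-\beta}M(\tau)$. ∎

**Proof of the upper bounds in Theorems 1(b) and 2(a).** Here $\kappa<\beta$. Take $\tau=C_1\varepsilon^{-p/(\beta-\kappa)}$, with $C_1\ge1$. By (3.3), $\tau\ge\varepsilon^{-\alpha}$.

If $T_\varepsilon>2(2\tau)^\sigma$, then Proposition 7 and Lemma 5 give $c\varepsilon^p\tau^\beta\le C\tau^\kappa$. This is false for large $C_1$. Hence
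$$T_\varepsilon\lesssim\varepsilon^{-\sigma p/(\beta-\kappa)},$$
which is the stated bound in both theorems. ∎

## 4. Blow-up at the critical exponent

We prove Theorems 1(d) and 2(b). In both, $\omega=|\xi|^2$ and $\kappa=\beta$.

Fix a small $\varepsilon$, on which constants may now depend, and suppose that $T_\varepsilon=\infty$. Lemma 5 and Proposition 7 give
$$c\rho^\kappa\le M(\rho)\le C\rho^\kappa\qquad\text{for all large }\rho. \tag{4.1}$$
Put $N=N(t,x)=(t+|x|^2)^{1/2}$. By the upper bound,
$$\iint_{N\ge1}FN^{-\nu}<\infty\qquad\text{for every }\nu>\kappa. \tag{4.2}$$

From now on, $\psi$ is defined by a nonzero radial function $\chi\ge0$. By (3.4),
$$|\psi_\rho|\lesssim\min\{1,(\rho/N)^{n/2}\}. \tag{4.3}$$

### 4.1 Summability over scales

**Lemma 8.** *The function $J(\rho)=\rho^{-\kappa}\iint_{N\ge1}F\psi_\rho$ belongs to $L^p((1,\infty),d\rho/\rho)$.*

*Proof.* By (4.2) and (4.3), as $\tau\to\infty$,
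$$A(\rho,\tau)\to A(\rho):=\varepsilon B(\psi_\rho)+\iint F\psi_\rho.$$
Fix $s\in[1,2]$ and an integer $j_0$. For $0\le j\le j_0$ and large $L$, apply (3.6) with $\rho_j=2^js$ and $\tau_j=L/\rho_j$.

The spatial weight is $w(x/L)$ for every $j$. The time intervals $[\rho_jL,2\rho_jL]$ do not overlap, and they lie in $[0,L^2]$. Since $\beta=\kappa$,
$$\sum_{j=0}^{j_0}\big|\rho_j^{-\kappa}A(\rho_j,\tau_j)\big|^p\lesssim L^{-\kappa}M(L)\lesssim1 .$$
Let $L\to\infty$, then let $j_0\to\infty$, and integrate with respect to $ds/s$. This shows that $\rho^{-\kappa}A(\rho)\in L^p(d\rho/\rho)$. Finally, $J(\rho)-\rho^{-\kappa}A(\rho)=O(\rho^{-\kappa})$. ∎

### 4.2 A positive self-similar wave

Self-similar test functions are a familiar tool for critical wave equations; see for example [ZH]. For $0<\nu<n/2$, define
$$\Psi_\nu=\int_0^\infty\rho^{-\nu}\psi_\rho\,\frac{d\rho}\rho .$$
By (4.3), the integral of the absolute value is $O(N^{-\nu})$. The function $\Psi_\nu$ is jointly continuous in $\nu$ and $(t,x)\ne(0,0)$. It is parabolically homogeneous of degree $-\nu$.

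**Lemma 9.** *In the cases of Theorems 1(d) and 2(b), there is $\zeta\in\mathbb C$ such that*
$$\operatorname{Re}(\zeta\Psi_\nu)\ge N^{-\nu}$$
*for $t\ge0$, $(t,x)\neq(0,0)$, and all $\nu$ sufficiently close to $\kappa$.*

*Proof.* By homogeneity and continuity, it suffices to show that $\Psi_\kappa$ maps the compact set $\{N=1,\ t\ge0\}$ into an open half-plane whose boundary passes through $0$.

Put $a=\kappa/2$ and $b=(n-\kappa)/2$. The spatial Fourier transform of $\Psi_\kappa$ is a positive multiple of $e^{it|\xi|^2}|\xi|^{-2b}$. In particular, $\Psi_\kappa(0,x)$ is a positive multiple of $|x|^{-\kappa}$.

For $z>0$, insert $|\xi|^{-2b}=\Gamma(b)^{-1}\int_0^\infty e^{-\lambda|\xi|^2}\lambda^{b-1}d\lambda$ and substitute $s=z/(z+\lambda)$. This gives
$$\mathcal F^{-1}\big(e^{-z|\xi|^2}|\xi|^{-2b}\big)(x)=c\,z^{-a}\int_0^1e^{-s|x|^2/(4z)}v(s)\,ds,\qquad v(s)=s^{a-1}(1-s)^{b-1},$$
with $c>0$. Continue analytically to $\operatorname{Re}z>0$, and let $z\to-it$. The function $Z=e^{i\pi a/2}\,\overline{\Psi_\kappa}$ then satisfies
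$$Z(t,x)=c'\,t^{-a}I\Big(\frac{|x|^2}{4t}\Big)\quad(t>0),\qquad I(y)=\int_0^1e^{iys}v(s)\,ds,$$
with $c'>0$. At $t=0$, it is nonzero and has argument $\pi a/2$.

The equations for the critical exponents give
$$a=\frac n4-\frac1{2p}\ \text{ for (S)},\qquad a=\frac n4-1-\frac1{2p}\ \text{ for (W)},\qquad b=\frac n2-a.$$

*Case 1: (S) with $3\le n\le5$, or (W) with $5\le n\le9$.* Here $a<1\le b$. For the borderline dimensions, note that $p=2$ for (S) with $n=3$, and that $p<2$ for (S) with $n=5$ and for (W) with $n=9$.

So $v$ is positive and strictly decreasing on $(0,1)$. Extend it by zero, and pair consecutive half-periods of $\sin(ys)$. This gives $\operatorname{Im}I(y)>0$ for $y>0$. Also $I(0)>0$.

Thus $Z\neq0$ and $0\le\arg Z<\pi$ everywhere. On the compact set the maximum of $\arg Z$ is less than $\pi$, which proves the claim.

*Case 2: (S) with $n=1,2$.* Here $p=(3+\sqrt{17})/2$ and $p=1+\sqrt2$, respectively. So
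$$(a,b)=(0.109\ldots,\,0.390\ldots)\quad\text{or}\quad(0.292\ldots,\,0.707\ldots).$$
In both cases $2a<b<1$. It suffices to show that $\operatorname{Re}I(y)>0$ for all $y\geq 0$.

Let $0\le y\le\pi$ and $0<s<\frac12$. Then $v(s)>v(1-s)$, $\cos(ys)>0$, and $\cos(ys)+\cos(y(1-s))\ge0$. Pairing $s$ with $1-s$ gives $\operatorname{Re}I(y)>0$.

For $y\ge\pi$, deform the contour to write $I=\int_0^{i\infty}-\int_1^{1+i\infty}$. The second integral has modulus at most $\Gamma(b)y^{-b}\le y^{-b}/b$. The first equals
$$\int_0^\infty e^{-yr}r^{a-1}\,\big[e^{i\pi a/2}(1-ir)^{b-1}\big]\,dr .$$
The bracket has argument $\frac{\pi a}2+(1-b)\arctan r$, which lies in $(0,\frac\pi2)$. For $r\le1$, its argument is at most $\pi/4$ and its modulus is at least $2^{-1/2}$. Therefore
$$\operatorname{Re}I(y)\ge\frac12\int_0^{1/y}(1-yr)r^{a-1}dr-\frac{y^{-b}}b=\frac{y^{-a}}{2a(a+1)}-\frac{y^{-b}}b .$$
This is positive if $b\pi^{b-a}>2a(a+1)$. For $n=1$, the left side exceeds $0.39$ and the right side is below $0.25$. For $n=2$, the left side exceeds $1$ and the right side is below $0.76$. ∎

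### 4.3 Conclusion

Let $\nu=\kappa+h$, with $h>0$ small. The constants below do not depend on $h$.

By (4.3), the scales $\rho\le1$ contribute $O(N^{-n/2})$ to $\Psi_\nu$. We use Lemma 9, then (4.2) and Fubini's theorem, and finally Lemma 8 and Hölder's inequality:
$$\iint_{N\ge1}FN^{-\nu}\lesssim\Big|\iint_{N\ge1}F\Psi_\nu\Big|\lesssim1+\int_1^\infty\rho^{-h}|J(\rho)|\frac{d\rho}\rho\lesssim h^{-1/p'} .$$

On the other hand, $\mathbf 1_{\{t\le\rho^2\}}w(x/\rho)\lesssim\min\{1,(\rho/N)^{n+1}\}$. So the lower bound in (4.1) gives
$$h^{-1}\lesssim\int_1^\infty\rho^{-\nu}M(\rho)\frac{d\rho}\rho\lesssim1+\iint_{N\ge1}FN^{-\nu}.$$

Hence $h^{-1}\lesssim h^{-1/p'}$ as $h\to0$, which is false. This proves Theorems 1(d) and 2(b). ∎

## 5. Stratified groups

On $\mathbb R^n$, Yordanov and Zhang [YZ] test the equation against $e^{-t}\int_{S^{n-1}}e^{x\cdot\xi}d\xi$. We construct a substitute by averaging normalized Green functions over distant poles.

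### 5.1 Geometric facts

Let $\exp_x$ be the sub-Riemannian exponential map, and put $E=d^2/2$. Let $\Sigma$ be the set of pairs of distinct points joined by a unique minimizing geodesic, where this geodesic is normal, is not abnormal, and has non-conjugate endpoints. Let $h_t$ be the kernel of $e^{-t\mathcal L}$. We use the following known facts; see also [BBN, §3].

1. The set $\Sigma$ is open and nonempty, and $E$ is smooth on it. The minimizer from $x$ to $y$ has initial covector $-\partial_xE(x,y)$, so that $y=\exp_x(-\partial_xE(x,y))$. See [Ag] and [ABB, Ch. 11].
2. For small $t$, $h_t(x,y)\asymp t^{-n/2}e^{-d(x,y)^2/4t}$, uniformly on compact subsets of $\Sigma$ [BA].
3. As $t\to0$, $4t\log h_t(x,y)\to-d(x,y)^2$, uniformly on compact sets [Le].

Let $G_\lambda=\int_0^\infty e^{-\lambda^2t}h_t\,dt$ be the Green function of $\mathcal L+\lambda^2$. Since $h_t\lesssim t^{-Q/2}$, the times $t\ge t_0$ contribute $O(e^{-\lambda^2t_0})$. For large $\lambda$, Fact 2 and Laplace's method give
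$$G_\lambda(x,y)\asymp\lambda^{(n-3)/2}e^{-\lambda d(x,y)}\quad\text{on compact subsets of }\Sigma. \tag{5.1}$$
Fact 3 and the inequality $\lambda^2t+r^2/(4t)\ge\lambda r$ give, for each $\mu>0$,
$$G_\lambda(x,y)\le C_\mu e^{-\lambda(d(x,y)-\mu)}\quad\text{on compact sets off the diagonal}. \tag{5.2}$$

### 5.2 Positive eigenfunctions

**Lemma 10.** *There is $\delta\in(0,1)$ with the following property. For every large $\lambda$, there is a smooth positive solution of $(\mathcal L+\lambda^2)\Phi_\lambda=0$ on $\{|x|<1+2\delta\}$ such that $\Phi_\lambda(e)=1$ and*
$$\Phi_\lambda(x)\le C\lambda^{-(n-1)/2}\,e^{\lambda\max\{|x|,\,1-\delta\}}\qquad(|x|\le1+\delta).$$

*Proof.* *Step 1: choice of a geodesic.* Choose $y_0$ with $(e,y_0)\in\Sigma$. Let $s\mapsto\exp_e(s\xi_0)$, $0\le s\le1$, be the minimizer from $e$ to $y_0$.

The Jacobian of $\exp_e$ at $s\xi_0$ is real analytic in $s$ and nonzero at $s=1$. The same holds for the reversed geodesic. So there is $s_0\in(0,1)$ such that $x_0=\exp_e(s_0\xi_0)$ is conjugate to neither endpoint.

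The two subarcs meeting at $x_0$ are unique minimizers, because the whole arc is. They are not abnormal, because the endpoints of a normal arc that is also abnormal are conjugate. Thus $(e,x_0)$ and $(x_0,y_0)$ lie in $\Sigma$. After a dilation, we may assume that $|x_0|=1<|y_0|$.

*Step 2: the excess in the triangle inequality.* Put
$$\mathcal E(x,y)=|x|+d(x,y)-|y|\ge0.$$
For $s$ near $s_0$, the map $y\mapsto\exp_e(s\exp_e^{-1}y)$ is a diffeomorphism near $y_0$. Call its inverse $Y(s,\cdot)$. By the triangle and Cauchy–Schwarz inequalities,
$$H(s,x,y):=\frac{E(e,x)}s+\frac{E(x,y)}{1-s}-E(e,y)\ge0,$$
with equality at $y=Y(s,x)$. Hence $\partial_yH(s,x,Y(s,x))=0$. Differentiating in $x$ gives
$$H_{yy}\,Y_x=-E_{yx}/(1-s).$$

The matrix $E_{yx}$ is invertible, as one sees by differentiating the identity in Fact 1 with respect to $y$. So $H_{yy}$ is invertible at the minimum, and therefore positive definite. In Euclidean coordinates near $(s_0,x_0,y_0)$, it follows that
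$$H(s,x,y)\ge c\,\|y-Y(s,x)\|^2.$$

Now take $s=|x|/(|x|+d(x,y))$, which is close to $s_0$. Then
$$H=\tfrac12\big[(|x|+d(x,y))^2-|y|^2\big]\le C\mathcal E(x,y).$$
So there are open neighbourhoods $U$ of $x_0$ and $V$ of $y_0$ such that
$$\mathcal E(x,y)\ge c\operatorname{dist}_{\rm Eucl}(y,\Gamma_x)^2\qquad(x\in U,\ y\in V),$$
where $\Gamma_x=\{Y(s,x):s\text{ near }s_0\}$ is a curve of uniformly bounded length. The points of $V$ within Euclidean distance $r$ of $\Gamma_x$ form a set of measure $O(r^{n-1})$. Hence
$$\int_Ve^{-\lambda\mathcal E(x,y)}dy\lesssim\lambda^{-(n-1)/2}\qquad(x\in U). \tag{5.3}$$

We take $U$ and $V$ so small that $\overline U\times\overline V$ and $\{e\}\times\overline V$ are compact subsets of $\Sigma$. By uniqueness of the minimizer, $\mathcal E(x,y_0)>0$ on the compact set $\{|x|=1\}\setminus U$. After shrinking $V$ and choosing $\delta$ small, we have $|y|\ge1+3\delta$ on $V$, and
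$$\mathcal E(x,y)\ge c_1>0\qquad\text{if }\big||x|-1\big|\le\delta,\ x\notin U,\ y\in V. \tag{5.4}$$

*Step 3: the eigenfunction.* Define
$$\Phi_\lambda(x)=\frac1{\operatorname{vol}V}\int_V\frac{G_\lambda(x,y)}{G_\lambda(e,y)}\,dy .$$
This is a smooth positive solution on $\{|x|<1+2\delta\}$, and $\Phi_\lambda(e)=1$.

Let $\big||x|-1\big|\le\delta$. If $x\in U$, the integrand is $O(e^{\lambda|x|-\lambda\mathcal E(x,y)})$ by (5.1), and (5.3) gives the required bound. If $x\notin U$, the integrand is $O(e^{\lambda|x|-c_1\lambda/2})$ by (5.1), (5.2) and (5.4), which is better than required. The bound for $|x|\le1-\delta$ follows from the maximum principle. ∎

### 5.3 Proof of Theorem 3

Suppose that $u$ is a global weak solution. This means that (3.1) holds with $P=\partial_t^2+\mathcal L$ for all $\varphi\in C_c^\infty([0,\infty)\times\mathbb G)$. By the support assumption, it is enough that $\varphi$ be smooth near the support of $u$ and vanish for large $t$.

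In this section put
$$M(T)=\int_0^T\!\!\int|u|^p,\qquad\kappa=Q+1-2p',\qquad\beta=Q-\frac p2(2Q-n-1).$$
The hypothesis $p\le p_S(2Q-n)$ is equivalent to $\kappa\le\beta$. Testing with $\eta(t/T)^\ell$, as in Lemma 5, gives
$$M(T)\lesssim T^\kappa\qquad(T\ge1). \tag{5.5}$$
Here we used $g\ge0$, and the fact that a ball of radius $r$ has volume $Cr^Q$.

Fix a large $\lambda_0\ge\max\{3,2/\delta\}$. Let $\rho\ge1$ and $\lambda=T/\rho\ge\lambda_0$. With $D_r$ denoting the group dilations, put
$$\psi(t,x)=e^{-t/\rho}\,\Phi_\lambda(D_{1/T}x).$$
Then $P\psi=0$. Apply Harnack's inequality [Bo] for $\mathcal L+1$ to $\Phi_\lambda\circ D_{1/\lambda}$. It gives $\psi\ge c>0$ for $t\le\rho$ and $|x|\le2\rho$, uniformly in $\rho$ and $T$.

Take $\varphi=\eta_1(t/T)\psi$, where $\eta_1\ge0$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[1+\delta/2,\infty)$. The left side of (3.1) is at least $c\,(M(\rho)+\rho^{-1})$, because
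$$B(\varphi)=\int(g+f/\rho)\,\psi(0)\gtrsim\rho^{-1}.$$

The function $uP\varphi$ is supported where $T\le t\le(1+\delta/2)T$ and $|x|\le t+1\le(1+\delta)T$. On this set, put
$$r=\frac{t+1-|x|}\rho\in[0,2\lambda].$$
Lemma 10 gives
$$|P\varphi|\lesssim(T\rho)^{-1}\psi\lesssim(T\rho)^{-1}\lambda^{-(n-1)/2}e^{-\delta r/2}.$$
By the volume formula for balls, the integral of $r^{-1/2}e^{-\delta r/2}$ over this set is $O(T^Q\rho)$.

Let $W(r)=r^{(p-1)/2}e^{-\delta r/2}$. We have
$$(T\rho)^{-p}\lambda^{-p(n-1)/2}(T^Q\rho)^{p-1}=\rho^{(p-1)\kappa}\lambda^{-\beta}.$$
So Hölder's inequality gives
$$\big(M(\rho)+\rho^{-1}\big)^p\lesssim\rho^{(p-1)\kappa}\lambda^{-\beta}\int_T^{2T}\!\!\int|u|^p\,W\Big(\frac{t+1-|x|}\rho\Big). \tag{5.6}$$

Taking $\rho=1$, we obtain $M(2T)\gtrsim T^\beta$ for large $T$. If $\kappa<\beta$, this contradicts (5.5).

If $\kappa=\beta$, it shows that $M(\rho)\gtrsim\rho^\kappa$ for all $\rho$ above some $\rho_1$. Inserting this in (5.6), we get
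$$\int_T^{2T}\!\!\int|u|^p\,W\Big(\frac{t+1-|x|}\rho\Big)\gtrsim T^\kappa\qquad(\rho_1\le\rho\le T/\lambda_0).$$
Sum over dyadic $\rho$. Since $\sum_{j\in\mathbb Z}W(2^{-j}s)$ is bounded uniformly in $s\ge0$, we obtain $M(2T)\gtrsim T^\kappa\log T$ for large $T$. This again contradicts (5.5). ∎
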